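\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}

\title[Half-space PNG with a general wall]{Half-space polynuclear growth with a general wall:\\ universality up to the depinning threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynuclear growth (PNG) on the half-line when the source at the wall is an arbitrary subordinator. Examples are a deterministic attraction and nucleations with any size distribution, for which no exact solution is known. Suppose that nucleations larger than $w$ occur at rate $o(w^{-3})$. We prove that there is a single transition as the source is sped up. At every speed below the depinning threshold, the passage field converges to the subcritical half-space directed landscape, and the height converges to the half-space KPZ fixed point from general initial data. At every speed above it, the fluctuations are Gaussian. The tail condition is necessary for the first statement. At the threshold, the wall changes passage values by exactly the order $T^{1/3}$, and the excess growth rate vanishes there between two powers. We do not identify the limit law at the threshold. The main geometric input, also proved here, is that the wall contacts of geodesics in the subcritical half-space directed landscape have dimension zero.
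\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A directed path in a random medium is pushed away from a hard wall, because the wall removes half of its choices. A reward for touching the wall competes with this effect. Kardar \cite{Kardar} predicted a depinning transition at a positive reward. Baik and Rains \cite{BR} solved this problem for Poisson and geometric last-passage percolation with one particular law for the wall. They found Tracy--Widom GSE fluctuations in the unbound phase, GOE fluctuations at the threshold, and Gaussian fluctuations in the bound phase. This picture is expected to hold regardless of the details of the wall.

The solvable case is now understood in great detail. Sasamoto and Imamura \cite{SI} studied the spatial process for half-space PNG, and Baik, Barraquand, Corwin, and Suidan \cite{BBCS} treated exponential weights. Barraquand and Corwin \cite{BC} found stationary measures. Zhang \cite{ZhangTASEP} obtained the transition laws of the half-space KPZ fixed point, and Dauvergne and Zhang \cite{DZ} constructed the half-space directed landscapes $\cL^\rho$, $\rho\in\mathbb R\cup\{-\infty\}$. Chen \cite{Chen} proved that half-space PNG with a Poisson source converges to these objects. In particular, every source rate $c<1$ gives the limit $\cL^{-\infty}$. All of these results use a wall whose law is matched to the bulk.

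Much less is known for other walls. Ginsburg \cite{Ginsburg} proved pinning and Gaussian fluctuations for general half-space lattice models whenever the wall raises the growth rate. We know of no corresponding result for the complementary phase. A wall that can be coupled below a subcritical Poisson source has the same limit as that source, but such a comparison cannot be expected to reach the true threshold. It leaves open an intermediate phase, in which the wall does not change the growth rate but does change the fluctuations. The full-space problem with a defect line shows how delicate this question is. There, an arbitrarily weak defect changes the growth rate \cite{BSS}, by an amount smaller than every power of its strength \cite{SSZ}.

We prove that half-space PNG has no intermediate phase. For every wall that satisfies a sharp tail condition, the whole unbound phase has the same scaling limit as the solvable one. The proof uses no formula, stationary measure, or knowledge of the threshold for the general wall.

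\subsection{Model and setting}
Bulk nucleations form a Poisson process of intensity $2\,dx\,dt$ on $(0,\infty)\times\mathbb R$, as in \cite{Chen}.

\begin{definition}[Wall]
A \emph{wall} is a nonzero subordinator with drift $a\geq0$ and L\'evy measure $\nu$, independent of the bulk. For $\theta\geq0$, let $\mu_\theta$ be the random measure on the time axis given by the increments of this subordinator run at speed $\theta$. Thus $\mu_\theta$ is $\theta a$ times Lebesgue measure, plus Poisson atoms whose times and sizes have intensity $\theta\,dt\,\nu(dw)$. We couple the measures $\mu_\theta$ so that they have independent nonnegative increments in $\theta$.
\end{definition}

The Poisson source is $a=0$, $\nu=\delta_1$. The choice $a=1$, $\nu=0$ is a deterministic reward $\theta$ per unit time spent at the wall.

\begin{definition}[Passage field and height]
Let $\mu$ be a locally finite measure on $\mathbb R$. The weight of a $1$-Lipschitz path $\gamma:[s,t]\to[0,\infty)$ is the number of bulk points on its graph with times in $(s,t]$, plus $\mu\{u\in(s,t]:\gamma(u)=0\}$. Let $L_\mu(x,s;y,t)$ be the maximal weight of a path from $(x,s)$ to $(y,t)$, or $-\infty$ if there is no such path. We write $L_\theta=L_{\mu_\theta}$ and $L_\theta(s,t)=L_\theta(0,s;0,t)$. The height started from $h_0$ is
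\[
 h_\theta(t,y;h_0)=\sup_{x\geq0}\{h_0(x)+L_\theta(x,0;y,t)\}.
\]
\end{definition}

The maximum exists because the weight is upper semicontinuous in the path. Passage values compose by maximization over an intermediate position, and disjoint time intervals are independent. The field $L_0$ has no wall reward and grows at rate $2$. By superadditivity, the \emph{excess growth rate}
\begin{equation}\label{eq:Delta}
 \Delta(\theta)=\lim_{t\to\infty}t^{-1}\E L_\theta(0,t)-2
 =\sup_{t>0}t^{-1}\E L_\theta(0,t)-2
\end{equation}
exists in $[0,\infty]$. The \emph{depinning threshold} is
\[
 \theta_c=\sup\{\theta\geq0:\Delta(\theta)=0\}.
\]
We measure the effect of the wall by the \emph{excess}
\begin{equation}\label{eq:excess}
 \cX_\theta[s,t]=\sup_{s\leq s'<t'\leq t}\{L_\theta(s',t')-L_0(s',t')\},
 \qquad \cX_\theta(t)=\cX_\theta[0,t].
\end{equation}
Lemma~\ref{lem:exchange} shows that $\cX_\theta[s,t]$ bounds $L_\theta-L_0$ for all endpoints with times in $[s,t]$.

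\subsection{KPZ universality and the depinning transition}
Define the rescaled field
\[
 L_{\theta,\varepsilon}(x,s;y,t)=\varepsilon^{1/2}
 L_\theta(\varepsilon^{-1}x,\varepsilon^{-3/2}s;\varepsilon^{-1}y,\varepsilon^{-3/2}t)
 -2\varepsilon^{-1}(t-s).
\]
Local uniform convergence refers to compact subsets of $\{x,y\geq0,\ s<t\}$, with the interpolation convention of \cite{Chen}. Our assumption on the wall is
\begin{equation}\label{eq:tail}
 \lim_{w\to\infty}w^3\,\nu[w,\infty)=0.
\end{equation}

\begin{theorem}[Universality of the two phases]\label{thm:main}
Assume \eqref{eq:tail}. Then $0<\theta_c<\infty$, and the following statements hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{Unbound phase.} For every $\theta<\theta_c$, we have $\E\cX_\theta(T)=o(T^{1/3})$ and
\[
 L_{\theta,\varepsilon}\Longrightarrow\cL^{-\infty}\quad\text{locally uniformly as }\varepsilon\downarrow0.
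\]
In particular, $T^{-1/3}(L_\theta(0,T)-2T)$ converges to the Tracy--Widom GSE law. Jointly with the field, the rescaled heights converge to the half-space KPZ fixed point $\mathfrak h^{-\infty}$ from any finite family of initial data covered by \cite[Corollary~3.27]{Chen}. These are step profiles whose rescalings converge locally in hypograph under a common linear upper bound. If $\int w^q\,\nu(dw)<\infty$ for some $q\geq3$, then $\E\cX_\theta(T)=O(T^{1/q+\kappa})$ for every $\kappa>0$.
\item \textup{Bound phase.} For every $\theta>\theta_c$, the variable $T^{-1/2}\bigl(L_\theta(0,T)-(2+\Delta(\theta))T\bigr)$ converges in law to a centered Gaussian with positive variance.
\end{enumerate}
\end{theorem}

The threshold itself belongs to neither phase.

\begin{theorem}[The threshold]\label{thm:critical}
Assume \eqref{eq:tail}. There are constants $c,C,p\in(0,\infty)$, independent of the wall, such that for all large $T$,
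\[
 cT^{1/3}\leq\E\cX_{\theta_c}(T)\leq CT^{1/3}.
\]
There is no sequence $\varepsilon\downarrow0$ along which $L_{\theta_c,\varepsilon}$ converges to $\cL^{-\infty}$. For all small $\delta>0$,
\[
 \Delta(\theta_c+\delta)\geq\delta^{p}.
\]
If $a=0$ and $\nu$ is finite, then also $\Delta(\theta_c+\delta)=O(\delta^{4/3})$.
\end{theorem}

Thus the transition has finite order, unlike the one for a defect line in full space \cite{SSZ}. For compound Poisson walls it is not of first order.

\begin{theorem}[The tail condition is necessary]\label{thm:necessary}
If \eqref{eq:tail} fails, then for no $\theta>0$ does $T^{-1/3}(L_\theta(0,T)-2T)$ converge to the GSE law. If $w^3\nu[w,\infty)$ is unbounded as $w\to\infty$, then $\theta_c=0$.
\end{theorem}

\begin{remark}[What remains open]
For the Poisson source, $\theta_c=1$, the limit at the threshold is $\cL^0$, and $\Delta(\theta)=(\theta-1)^2/\theta$ for $\theta\geq1$. We expect the limit $\cL^0$ and the exponent $2$ for every wall with light tails. We prove neither statement. Our results also keep the Poisson bulk.
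\end{remark}

\subsection{Wall contacts}
Write $\cL=\cL^{-\infty}$ and $\cL(s,t)=\cL(0,s;0,t)$. The set of times at which some geodesic from $(0,s)$ to $(0,t)$ touches the wall is
\[
 Z(s,t)=\{u\in(s,t):\cL(s,u)+\cL(u,t)=\cL(s,t)\}.
\]
For $Z\subset\mathbb R$, let $\#Z$ be the number of integers $i$ such that $Z$ meets $(i,i+1)$. For integers $s<t$, put
\[
 N[s,t]=\max_{s\leq s'<t'\leq t}\#Z(s',t').
\]

\begin{theorem}[Sparse wall contacts]\label{thm:contacts}
For every $\kappa>0$, there is $C_\kappa<\infty$ such that $\|N[0,T]\|_2\leq C_\kappa T^\kappa$ for all integers $T\geq1$.
\end{theorem}

By scaling and the Borel--Cantelli lemma, almost surely every set $Z(s,t)$ has upper box dimension zero. In comparison, a geodesic in the full-space landscape meets a vertical line in a set of dimension $1/3$ \cite{GZ}. The gap between these two exponents drives our proof.

\subsection{Proof strategy and organization}
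Section~\ref{sec:contacts} proves Theorem~\ref{thm:contacts}. The explicit stationary measures show that a subcritical Poisson source raises the expected height by a bounded amount, however long it acts. We show that each wall contact gives this source a chance to gain. Hence there are few contacts. Planar ordering makes the bound uniform in the endpoints.

Section~\ref{sec:universality} turns this bound into a finite-size criterion. If $T^{-1/3}\E\cX_\theta(T)$ is below an absolute constant at one large scale, then it tends to zero. This quantity is at most of order one for $\theta\leq\theta_c$, and the expected wall-to-wall excess is convex in $\theta$. Convexity gives a Lipschitz bound in $\theta$ that is uniform in $T$. The criterion therefore propagates from $\theta=0$ to every $\theta<\theta_c$.

The path exchange below extends the comparison in \cite[Proposition~3.10]{DZ} and \cite[Lemma~3.14]{Chen}. Controlling a reinforcement through the visits of near-geodesics is the approach of \cite{SSZ}. Combining a forbidden range of values with continuity in a parameter is the bootstrap familiar from the lace expansion \cite{Slade}. The bound with exponent $4/3$ follows the argument of \cite{CCFS}.

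Throughout, $c$ and $C$ denote positive constants that may change from line to line.

\section{Wall contacts in the half-space directed landscape}\label{sec:contacts}

Section~\ref{subsec:inputs} records the planar inequalities and the known results that we use. Section~\ref{subsec:stationary} bounds the contacts of a geodesic with stationary terminal data. Section~\ref{subsec:uniform} proves Theorem~\ref{thm:contacts}.

\subsection{Path exchange and solvable inputs}\label{subsec:inputs}
For functions $f,g$ on $[0,\infty)$, write $f\preceq g$ if $g-f$ is nondecreasing. Put
\[
 \langle f,g\rangle=\sup_{x\geq0}\{f(x)+g(x)\},\qquad
 \Gamma(f,g)=\langle f,g\rangle-f(0)-g(0).
\]
The \emph{gap} $\Gamma$ is nonnegative, and is nondecreasing in each argument for the order $\preceq$.

\begin{lemma}[Path exchange]\label{lem:exchange}
Fix $s<t$ and omit these times from the notation. For measures $\mu,\mu_1,\mu_2$,
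\begin{equation}\label{eq:exchange}
 L_{\mu+\mu_1}(x;y)+L_{\mu+\mu_2}(x';y')
 \leq L_{\mu+\mu_1+\mu_2}(x\wedge x';y\wedge y')+L_\mu(x\vee x';y\vee y').
\end{equation}
Consequently:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $0\leq L_\theta(x,s;y,t)-L_0(x,s;y,t)\leq L_\theta(s,t)-L_0(s,t)$ whenever $|x-y|\leq t-s$;
\item if $\mu\geq\mu'$ and $x\leq x'$, then $L_\mu(x;\cdot)\preceq L_{\mu'}(x';\cdot)$ where both are finite;
\item $\theta\mapsto\E L_\theta(s,t)$ is convex whenever it is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace two optimal paths by their pointwise minimum and maximum. The total number of bulk points collected is unchanged. The minimum touches the wall on the union of the two contact sets, and the maximum touches it on their intersection. So the total $\mu$-reward is unchanged, and the minimum collects all of the $\mu_1$- and $\mu_2$-rewards. This proves \eqref{eq:exchange}.

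Statements (i) and (ii) are special cases. For (iii), take all endpoints at zero, $\mu=\mu_\theta$, and $\mu_1,\mu_2$ independent copies of $\mu_\delta$. Taking expectations gives midpoint convexity, and a monotone midpoint convex function is convex.
\end{proof}

We use four known results.

\begin{enumerate}[label=\textup{(I\arabic*)},leftmargin=*]
\item \emph{Convergence} \cite[Theorems~1.11 and~1.13, Corollary~3.27]{Chen}. With no source, the rescaled field converges locally uniformly to $\cL$. With a Poisson source of rate $e^{\rho\varepsilon^{1/2}}$, it converges to $\cL^\rho$. The convergence is joint with that of the heights, whose limits are given by the variational formula.

\item \emph{Stationarity} \cite[Theorem~1.5 and Section~2.1.2]{Chen}. Let $S_1,S_2$ be independent continuous-time walks with up and down rates one. Let $Y$ be an independent geometric variable with mean $c/(1-c)$. For $0\leq c<1$, the profile
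\[
 H^c(x)=S_2(x)+\Bigl(\sup_{y\leq x}\{S_1(y)-S_2(y)\}-Y\Bigr)_+
\]
is stationary, up to a vertical shift, for the Poisson source of rate $c$. Its steps have density $2$, so the expected height grows at rate $2$.

\item \emph{One-point laws} \cite{BR}, \cite[Lemma~3.12]{Chen}. For $t,r\geq1$,
\[
 \P\bigl(L_0(0,t)\leq2t-rt^{1/3}\bigr)\leq Ce^{-cr^3}.
\]
The variable $\cL(0,1)$ has the GSE law. The law of $\cL^\rho(0,0;0,1)$ is continuous in $\rho$, and at $\rho=0$ it is the law of a Tracy--Widom GOE variable $\chi$. This variable satisfies $\log\P(\chi>r)\sim-\frac23r^{3/2}$.

\item \emph{Comparison with full space} \cite[Lemma~3.14]{Chen}, \cite{DV}. The field $\cL$ can be coupled with the directed landscape $\cL^{\rm full}$ so that
\[
 \cL^{\rm full}(x,0;y,1)-\cL^{\rm full}(0,0;0,1)+\cL(0,1)\leq\cL(x,0;y,1)\leq\cL^{\rm full}(x,0;y,1).
\]
Moreover, $\sup_{x\in\mathbb R}\cL^{\rm full}(x,0;0,1)$ has the law of $2^{-2/3}\chi$ \cite{Johansson}.
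\end{enumerate}

By (I1), the field $m^{-1}\cL^{\rho/m}(m^2x,m^3s;m^2y,m^3t)$ has the law of $\cL^\rho$. In particular, $\cL$ is scale invariant. All these fields are invariant under time translation and time reversal. Taking a joint subsequential limit with a common bulk couples $\cL\leq\cL^\rho$. This pair has stationary independent time increments and inherits Lemma~\ref{lem:exchange}(ii).

Apply \cite[Corollary~10.7]{DOV} to the stationary field $\cL^{\rm full}(x,0;y,1)+(x-y)^2$ on unit squares, and take a union bound. Together with (I3) and (I4), this gives
\begin{equation}\label{eq:shape}
 |\cL(x,0;y,1)+(x-y)^2|\leq\mathfrak C+C\log^{2/3}(2+x+y),
 \qquad \P(\mathfrak C>r)\leq Ce^{-cr^{3/2}}.
\end{equation}
Next apply (I3) to the dyadic intervals of length $2^{-j}$, with threshold $-cr2^{-j/6}$. A union bound and superadditivity give
\begin{equation}\label{eq:chaining}
 \P\Bigl(\inf_{0\leq s<t\leq1}\cL(s,t)<-r\Bigr)\leq Ce^{-cr^3}.
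\end{equation}

Let $B$ be the diffusive limit of $H^0$. By Pitman's theorem \cite{Pitman},
\begin{equation}\label{eq:pitman}
 B=\beta+R,
\end{equation}
where $\beta$ is a standard Brownian motion and $R$ is an independent three-dimensional Bessel process. By (I1) and (I2), $B$ is stationary for $\cL$ up to a vertical shift. Its oscillation on an interval is at most a constant times the oscillation of the two underlying Brownian motions.

From now on, $B$ is independent of the landscapes, and
\[
 A_t=\cL(0,0;\cdot,t),\qquad A_t^\rho=\cL^\rho(0,0;\cdot,t).
\]

\begin{lemma}[Total gain from a subcritical source]\label{lem:budget}
For $\rho<0$ and $T>0$,
\[
 \E\bigl[\langle A_T^\rho,B\rangle-\langle A_T,B\rangle\bigr]\leq1/|\rho|.
\]
\end{lemma}

\begin{proof}
Use the same walks for $H^0$ and $H^c$, so that $H^0\leq H^c+Y$. Start PNG from $H^0$. By (I2), the expected height at the wall at time $t$ is $2t$ without a source, and is at most $2t+c/(1-c)$ with a source of rate $c$. The difference of the two heights is nonnegative. Take $c=e^{\rho\varepsilon^{1/2}}$, multiply by $\varepsilon^{1/2}$, and apply (I1) and Fatou's lemma. Time reversal gives the stated form.
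\end{proof}

\subsection{Contacts with stationary terminal data}\label{subsec:stationary}
Fix an integer $T$, and evolve $B$ backward from time $T$:
\[
 B_t(x)=\sup_{y\geq0}\{\cL(x,t;y,T)+B(y)\}.
\]
The profile $B_t-B_t(0)$ has the law of $B$, and is independent of the landscapes before time $t$. The contact times of the optimal paths for $\langle A_T,B\rangle$ form the set
\[
 Z_B(T)=\{t\in(0,T):\Gamma(A_t,B_t)=0\}.
\]

\begin{proposition}\label{prop:stationary}
For every $\kappa>0$, we have $\E\#Z_B(T)\leq C_\kappa T^\kappa$.
\end{proposition}

\begin{proof}
We may assume that $\kappa<1/4$ and that $T$ is large. We prove the bound with $5\kappa$ in place of $\kappa$. Call an event \emph{negligible} if its probability is $O(T^{-2})$, uniformly in the times and scales below. Fix an integer $t$ with $1\leq t\leq T-T^{3\kappa}$. Let $\mathcal C_t$ be the event that $Z_B(T)$ meets $(t,t+1)$.

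\smallskip
\emph{Step 1: A regular scale.}
Evolve an independent copy of $B$ forward from time $0$ to time $t$, and let $\widetilde B$ be the result, recentered at the wall. It has the law of $B$, and Lemma~\ref{lem:exchange}(ii) gives $A_t\preceq\widetilde B$.

Say that $f$ is \emph{regular at scale $m$} if
\begin{equation}\label{eq:regular}
 f(x)-f(0)\leq C_1(m+x/m)\qquad\text{for all }x\geq0.
\end{equation}
Let $\mathcal M$ be the set of powers of two in $[\log^3T,T^\kappa]$. We claim that $C_1=C_1(\kappa)$ can be chosen so that, outside a negligible event, $A_t$ is regular at some scale $m\in\mathcal M$.

Let $2^j\zeta_j$ be the sum of the oscillations on $[4^j,4^{j+1}]$ of the two Brownian motions underlying $\widetilde B$. The variables $\zeta_j$, $j\in\mathbb Z$, are independent and identically distributed with Gaussian tails, and
\[
 \sup_{x\geq0}\frac{\widetilde B(x)}{2^k+2^{-k}x}\leq C\sum_{j\in\mathbb Z}2^{-|j-k|}\zeta_j .
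\]
Sum this over $2^k\in\mathcal M$. The exponential of the sum has expectation at most $e^{C|\mathcal M|}$. Since $|\mathcal M|\geq c\kappa\log T$, Markov's inequality proves the claim. We also take $C_1$ large enough that $B$ is regular at any given scale with probability at least $1/2$.

\smallskip
\emph{Step 2: A contact forces a small gap.}
Suppose that $s\in Z_B(T)\cap(t,t+1)$. Then $\langle A_t,B_t\rangle=A_s(0)+B_s(0)$, and superadditivity gives
\[
 B_s(0)\leq B_t(0)-\cL(t,s),\qquad A_s(0)\leq A_{t+1}(0)-\cL(s,t+1).
\]
Outside a negligible event, $\widetilde B(x)\leq(1+x)\log T$ for all $x$. By \eqref{eq:shape}, we then have $A_{t+1}(0)\leq A_t(0)+C\log^2T$, again outside a negligible event. Combining these bounds with \eqref{eq:chaining} shows that, up to a negligible event,
\begin{equation}\label{eq:smallgap}
 \mathcal C_t\subset\{\Gamma(A_t,B_t)\leq\log^3T\}.
\end{equation}

Fix $m\in\mathcal M$, and put $u=t+m^3$ and $\lambda=\log^{3/4}T$. Note that $\lambda=o(\log T)$, while $\lambda^{3/2}/\log T\to\infty$. Outside a negligible event, Brownian tail bounds give
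\[
 |B_u(y)-B_u(x)|\leq\frac{(x-y)^2}{2m^3}+\frac{\lambda m}4
 \qquad\text{for }x\leq T^2,\ y\geq0.
\]
By \eqref{eq:shape} at scale $m$, it follows that, outside a negligible event,
\begin{equation}\label{eq:close}
 |B_t(x)-B_u(x)|\leq\lambda m\qquad\text{for }x\leq T^2.
\end{equation}
Outside a negligible event, for all $x\geq T^2$ we have $A_t(x)-A_t(0)\leq-x^2/(2T)$, while the increments of $B_t$ and $B_u$ over $[0,x]$ are at most $x$. Such $x$ therefore do not contribute to the gaps, and
\begin{equation}\label{eq:gaps}
 |\Gamma(f,B_t)-\Gamma(f,B_u)|\leq2\lambda m\qquad\text{for every }f\preceq A_t.
\end{equation}

\smallskip
\emph{Step 3: An event on which the source wins.}
We claim that there are $\rho<0$, $S\geq7$, and $r\geq0$, depending only on $C_1$, such that the event
\[
 \mathcal F=\{\cL^\rho(0,0;0,1)\geq r+1\}\cap
 \Bigl\{\sup_{x,y\geq0}\bigl[C_1(2+x+y)-Sy+\cL(x,0;y,1)\bigr]\leq r\Bigr\}
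\]
has probability at least some $p_0>0$, under any coupling of the two fields.

As $S\to\infty$, the supremum decreases to $2C_1+\sup_x[C_1x+\cL(x,0;0,1)]$, by \eqref{eq:shape} and continuity. By (I4) and the shear invariance of $\cL^{\rm full}$, this limit is stochastically bounded by $2C_1+C_1^2/4+2^{-2/3}\chi$. The probability that it exceeds $r-1$ is thus at most $\exp(-(\frac43-o(1))r^{3/2})$. For large $r$, this is smaller than $\P(\chi>r+2)$. Fix such an $r$. Then take $\rho<0$ close to zero, using (I3), and take $S$ large. With these choices, the probability of the first event exceeds the probability that the second one fails. This proves the claim.

Let $\mathcal F_{t,m}$ be the rescaled copy of $\mathcal F$ on the time interval $[t,u]$, for the pair $(\cL,\cL^{\rho/m})$.

\smallskip
\emph{Step 4: A small gap gives a gain.}
Put $f=A_t^{\rho/m}$ and $\widehat B=B_u-B_u(0)$. These two profiles and the landscapes on $[t,u]$ are independent, and $f\preceq A_t$. For a terminal profile $b$, the gain from using the source on $[t,u]$ is
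\[
 \mathcal G_{t,m}(b)=\sup_{x,y}\{f(x)+\cL^{\rho/m}(x,t;y,u)+b(y)\}
 -\sup_{x,y}\{f(x)+\cL(x,t;y,u)+b(y)\}\geq0.
\]
Let $\mathcal O$ be the event that $f$ is regular at scale $m$ and $\Gamma(f,\widehat B)\leq3\lambda m$. By \eqref{eq:smallgap}, \eqref{eq:gaps}, and the monotonicity of $\Gamma$,
\begin{equation}\label{eq:CtoO}
 \P(\mathcal C_t,\ A_t\text{ is regular at scale }m)\leq\P(\mathcal O)+O(T^{-2}).
\end{equation}

Given $f$, the event $\mathcal O$ is decreasing in $\widehat B$ for the pointwise order. So is the event $\mathcal R$ that $\widehat B$ is regular at scale $m$. The processes $\beta$ and $R$ in \eqref{eq:pitman} are independent, stochastically monotone Markov processes on the line, so Harris' inequality applies to their sum. Hence
\[
 \P(\mathcal O\cap\mathcal R\cap\mathcal F_{t,m})\geq\tfrac12p_0\,\P(\mathcal O).
\]

Set $\varphi(y)=Sm\min(y/m^2,\lambda)$. We claim that
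\begin{equation}\label{eq:gain}
 \mathcal G_{t,m}(\widehat B-\varphi)\geq m
\end{equation}
on $\mathcal O\cap\mathcal R\cap\mathcal F_{t,m}$, provided \eqref{eq:close} and \eqref{eq:gaps} hold. Normalize $f(0)=0$. Choosing $x=y=0$ shows that the first supremum in the gain is at least $(r+1)m$. In the second supremum, the terms with $y\leq\lambda m^2$ are at most $rm$, by the regularity of $f$ and $\widehat B$ and the definition of $\mathcal F_{t,m}$. The terms with $y>\lambda m^2$ are at most
\[
 \langle f,B_t\rangle-B_u(0)-S\lambda m
 =\Gamma(f,B_t)+B_t(0)-B_u(0)-S\lambda m\leq(6-S)\lambda m\leq0.
\]
This proves \eqref{eq:gain}.

Finally, remove $\varphi$ by a Cameron--Martin shift of $\beta$. We have $\int\varphi'^2=S^2\lambda$. Under the shifted law, the likelihood ratio exceeds $T^\kappa$ with probability at most $\exp(-c\log^2T/\lambda)$, which is negligible. Therefore
\begin{equation}\label{eq:OtoG}
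 \P(\mathcal O)\leq CT^\kappa\,\P\bigl(\mathcal G_{t,m}(\widehat B)\geq m\bigr)+O(T^{-2})
 \leq CT^\kappa m^{-1}\E\mathcal G_{t,m}(\widehat B)+O(T^{-2}).
\end{equation}

\smallskip
\emph{Step 5: Summation.}
By composition,
\[
 \mathcal G_{t,m}(\widehat B)=\langle A_u^{\rho/m},B_u\rangle-\langle A_t^{\rho/m},B_t\rangle.
\]
These differences telescope when $t$ runs through a residue class modulo $m^3$. Their sum is at most $\langle A_T^{\rho/m},B\rangle-\langle A_T,B\rangle$, whose expectation is at most $m/|\rho|$ by Lemma~\ref{lem:budget}. Summing \eqref{eq:OtoG} over all $t$ thus gives at most $CT^\kappa m^3$. Now sum \eqref{eq:CtoO} over $t$ and $m\in\mathcal M$, and use Step~1. The omitted values of $t$ number at most $T^{3\kappa}+2$. We obtain $\E\#Z_B(T)\leq CT^{5\kappa}$.
\end{proof}

\subsection{Uniformity in the endpoints}\label{subsec:uniform}
For space--time points $P$ and $Q$, with $P$ earlier than $Q$, let $Z(P;Q)$ be the set of intermediate times $u$ such that
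\[
 \Gamma\bigl(\cL(P;\cdot,u),\cL(\cdot,u;Q)\bigr)=0.
\]
This extends the definition of $Z(s,t)$. Lemma~\ref{lem:exchange}(ii) and composition have two consequences. First, moving an endpoint toward the wall can only enlarge $Z(P;Q)$. Second,
\begin{equation}\label{eq:restriction}
 Z(P;Q)\cap(s,t)\subset Z(s,t)
\end{equation}
whenever $[s,t]$ lies between the times of $P$ and $Q$.

\begin{lemma}\label{lem:fixedtime}
For fixed $u$, almost surely there are no $s<u<t$ with $u\in Z(s,t)$.
\end{lemma}

\begin{proof}
By \eqref{eq:restriction}, it suffices to consider the events $E_r=\{0\in Z(-r,r)\}$. They decrease in $r$, and by scaling they all have the same probability. So they agree up to null sets. Thus $E_1$ is independent of the landscape on $[-1,-r]\cup[r,1]$ for every $r>0$. By continuity and composition, these restrictions determine the landscape on $[-1,1]$. Hence $\P(E_1)\in\{0,1\}$. If $\P(E_1)=1$, taking expectations gives $2\,\E\cL(0,1)=2^{1/3}\E\cL(0,1)$. This is impossible, because the GSE law has negative mean.
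\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contacts}]
Write $n(T)=\E N[0,T]$.

\smallskip
\emph{Step 1: Tails.}
By \eqref{eq:restriction}, $N$ is subadditive over adjacent intervals, and $N[i,i+1]\leq1$. Let $\tau$ be the first integer at which $N[0,\tau]>2n(T)$. Then $\P(\tau\leq T)\leq1/2$ and $N[0,\tau]\leq2n(T)+1$. Restarting at $\tau$ gives
\begin{equation}\label{eq:Ntail}
 \P\bigl(N[0,T]>k(2n(T)+1)\bigr)\leq2^{-k},\qquad k\in\mathbb N.
\end{equation}
In particular, $\|N[0,T]\|_2\leq C(n(T)+1)$. It remains to bound $n(T)$.

\smallskip
\emph{Step 2: Fixed endpoints.}
We show that for every $\eta>0$ and every even integer $t$,
\begin{equation}\label{eq:fixedends}
 \E\#Z(0,t)\leq C_{\eta,\kappa}t^\kappa+\eta\,(n(t)+1).
\end{equation}
By time reversal, it suffices to count contacts in $(0,t/2)$.

Let $x_0=\eta_1t^{2/3}$. Let $\pi$ be the conditional probability, given $\cL$, that $A_{t/2}+B$ has a maximizer in $[0,x_0]$. A Cameron--Martin shift of $\beta$ shows that $\pi>0$ almost surely. Let $\mathcal H$ be the event that $\pi\geq\eta_2$ and that every maximizer of $A_{t/2}+\cL(\cdot,t/2;0,t)$ is at least $x_0$. By scaling, $\P(\mathcal H)$ does not depend on $t$. By Lemma~\ref{lem:fixedtime}, we can make it as close to one as we wish, by choosing first $\eta_1$ and then $\eta_2$ small.

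On $\mathcal H$, moving the endpoint toward the wall gives
\[
 Z(0,t)\cap(0,t/2)\subset Z\bigl((0,0);(x_0,t/2)\bigr).
\]
If $A_{t/2}+B$ has a maximizer in $[0,x_0]$, the set on the right is contained in $Z_B(t/2)$. Therefore
\[
 \E\#\bigl(Z(0,t)\cap(0,t/2)\bigr)
 \leq\eta_2^{-1}\E\#Z_B(t/2)+\|N[0,t]\|_2\,\P(\mathcal H^{\rm c})^{1/2}.
\]
Proposition~\ref{prop:stationary} and Step~1 give \eqref{eq:fixedends}.

\smallskip
\emph{Step 3: Recursion.}
Let $M$ be even and $T=M^j$ with $j\geq2$. Divide $[0,T]$ into $M$ equal intervals. Any $[s,t]\subset[0,T]$ splits into an interval with endpoints on this grid and at most two shorter pieces, each contained in one grid interval. By \eqref{eq:restriction}, \eqref{eq:Ntail}, and \eqref{eq:fixedends},
\[
 n(T)\leq C\log M\,\bigl(n(T/M)+1\bigr)+M^2\bigl[C_{\eta,\kappa}T^\kappa+\eta(n(T)+1)\bigr].
\]
Choose $M$ so that $C\log M\leq M^\kappa/4$, and then take $\eta=1/(2M^2)$. This gives $n(T)\leq\frac12M^\kappa n(T/M)+C_\kappa T^\kappa$. Hence $n(T)/T^\kappa$ is bounded along powers of $M$, and monotonicity covers all other $T$.
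\end{proof}

\section{KPZ universality}\label{sec:universality}

Section~\ref{subsec:excess} collects estimates on the excess, and Section~\ref{subsec:criterion} proves the finite-size criterion. Section~\ref{subsec:continuation} treats the unbound phase and the threshold. The last two subsections treat the bound phase and heavy tails. We assume \eqref{eq:tail} until Section~\ref{subsec:heavy}.

\subsection{Estimates on the excess}\label{subsec:excess}
Under \eqref{eq:tail}, the mean $\bar\mu=\E\mu_1(0,1]$ is finite and positive. The path that stays at the wall gives $\Delta(\theta)\geq\theta\bar\mu-2$, so $\theta_c<\infty$. We consider $\theta\leq\theta_c+1$ in this subsection and the next.

Put $D_\theta(s,t)=L_\theta(s,t)-L_0(s,t)$, and define the normalized means
\[
 d_\theta(t)=t^{-1/3}\E D_\theta(0,t),\qquad g_\theta(t)=t^{-1/3}\E\cX_\theta(t).
\]
By Lemma~\ref{lem:exchange}(i) and composition, both $D_\theta$ and $\cX_\theta$ are subadditive over adjacent time intervals. Both are bounded by the $\mu_\theta$-mass of the interval. For fixed $t$, the function $\theta\mapsto g_\theta(t)$ is continuous, and $\theta\mapsto d_\theta(t)$ is convex by Lemma~\ref{lem:exchange}(iii).

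Subadditivity, \eqref{eq:Delta}, and (I3) give an absolute constant $C_0\geq1$ such that, for $t\geq1$,
\begin{equation}\label{eq:apriori}
 \Delta(\theta)\,t^{2/3}\leq d_\theta(t)\leq\Delta(\theta)\,t^{2/3}+C_0,
 \qquad d_\theta(t)\leq g_\theta(t).
\end{equation}
By the supremum in \eqref{eq:Delta}, $\Delta(\theta_c)=0$. Hence $d_\theta\leq C_0$ for $\theta\leq\theta_c$.

Let $J(t)$ be the $L^{5/2}$ norm of the largest atom of $\mu_{\theta_c+1}$ in $(0,t]$, and put $j(t)=t^{-1/3}J(t)$. For every $b>0$,
\[
 J(t)^{5/2}\leq b^{5/2}+Ct\int_b^\infty w^{3/2}\nu[w,\infty)\,dw .
\]
Take $b=\eta t^{1/3}$ and use \eqref{eq:tail}. Letting $t\to\infty$ and then $\eta\downarrow0$ shows that
\begin{equation}\label{eq:j}
 j(t)\longrightarrow0.
\end{equation}
If $\int w^q\,\nu(dw)<\infty$ with $q\geq3$, then $J(t)=O(t^{1/q})$.

\begin{lemma}[Maximum over blocks]\label{lem:max}
There is an absolute constant $C$ such that, for $K\geq2$ and $t>0$,
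\[
 \Bigl\|\max_{0\leq i<K}\cX_\theta[it,(i+1)t]\Bigr\|_2\leq C\log K\,\bigl(\E\cX_\theta(t)+J(Kt)\bigr).
\]
\end{lemma}

\begin{proof}
The process $u\mapsto\cX_\theta[0,u]$ is adapted and nondecreasing, and its increments are bounded by those of $\mu_\theta$. Put $b=2\E\cX_\theta(t)$, and stop this process when it first exceeds $b$. The stopping time is smaller than $t$ with probability at most $1/2$. The overshoot is at most the size of an atom.

Restart at each such time. In block $i$, the number $G_i$ of restarts satisfies $\P(G_i\geq k)\leq2^{-k}$. By subadditivity, the excess of the block is at most $(G_i+1)(b+W)$, where $W$ is the largest atom in $(0,Kt]$. Now apply H\"older's inequality, using $\|\max_i(G_i+1)\|_{10}\leq C\log K$ and $\|W\|_{5/2}\leq J(Kt)$.
\end{proof}

The next lemma bounds $g_\theta$ by the convex quantity $d_\theta$.

\begin{lemma}[From fixed endpoints to all endpoints]\label{lem:dtog}
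There are absolute constants $M\geq2$ and $C_2$ such that, for $t>0$ and $k\in\mathbb N$,
\begin{equation}\label{eq:dtog}
 g_\theta(M^kt)\leq2^{-k}g_\theta(t)+C_2\sup_{t\leq u\leq M^kt}\{d_\theta(u)+j(u)\}.
\end{equation}
\end{lemma}

\begin{proof}
Split any subinterval of $[0,Mt]$ along the grid $t\mathbb Z$. Subadditivity gives
\[
 \cX_\theta(Mt)\leq2\max_{0\leq i<M}\cX_\theta[it,(i+1)t]+\sum_{0\leq i<i'\leq M}D_\theta(it,i't).
\]
Take expectations and apply Lemma~\ref{lem:max}. Choose $M$ so that the resulting coefficient $CM^{-1/3}\log M$ of $g_\theta(t)$ is at most $1/2$. This proves the case $k=1$, and iteration gives \eqref{eq:dtog}.
\end{proof}

\subsection{A finite-size criterion}\label{subsec:criterion}

\begin{proposition}[Contraction]\label{prop:contraction}
For every $\kappa>0$, there are an integer $K\geq64$ and constants $\delta_0,t_0>0$, none depending on the wall, with the following property. If $t\geq t_0$ and $g_\theta(t)\leq\delta_0$, then
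\begin{equation}\label{eq:contraction}
 \E\cX_\theta(Kt)\leq K^\kappa\bigl(\E\cX_\theta(t)+J(Kt)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Nearly optimal chains.}
For a function $F(s,s')$ and $\eta\geq0$, let $\mathcal N_\eta(F)$ be the largest number of points in a chain $0\leq s_0<\dots<s_k\leq K$ such that
\[
 s_{i+1}-s_i\geq1,\qquad F(s_0,s_k)-\sum_{i<k}F(s_i,s_{i+1})\leq\eta.
\]
Single points count as chains, and $\mathcal N_\eta\leq K+1$.

Take $F=\cL$. The interior points of a chain with $\eta=0$ lie in $Z(s_0,s_k)$. By Lemma~\ref{lem:fixedtime} they are not integers, so they lie in distinct open unit intervals. Thus $\mathcal N_0(\cL)\leq N[0,K]+2$. By compactness and continuity, $\mathcal N_\eta(\cL)$ decreases to $\mathcal N_0(\cL)$ as $\eta\downarrow0$.

Let $F_t(s,s')=t^{-1/3}[L_0(ts,ts')-2t(s'-s)]$. By (I1), $F_t$ converges in law to $\cL$, uniformly on $\{0\leq s,\ s+1\leq s'\leq K\}$. Hence
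\[
 \limsup_{t\to\infty}\|\mathcal N_\eta(F_t)\|_2\leq\|\mathcal N_{2\eta}(\cL)\|_2 .
\]
By Theorem~\ref{thm:contacts}, for every $K$ there are $\eta,t_0>0$ such that
\begin{equation}\label{eq:chains}
 \|\mathcal N_\eta(F_t)\|_2\leq C_\kappa K^{\kappa/2}\qquad\text{for }t\geq t_0,
\end{equation}
where $C_\kappa$ does not depend on $K$. This estimate involves only the model without a source.

\smallskip
\emph{Step 2: The gain of an optimal path.}
Put $\mathcal Y=\max_{0\leq i<K}\cX_\theta[it,(i+1)t]$. Take an optimal path for $L_\theta(s,s')$, where $[s,s']\subset[0,Kt]$. Let $I$ be the set of blocks $(it,(i+1)t]$ during which it touches the wall. In each such block, replace the path by an $L_0$-optimal path with the same endpoints. By Lemma~\ref{lem:exchange}(i),
\[
 D_\theta(s,s')\leq|I|\,\mathcal Y.
\]

Choose one contact time in every second block of $I$. We get at least $|I|/2$ times $s_0<\dots<s_k$, separated by at least $t$. Every part of an optimal path is optimal, so
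\[
 L_0(s_0,s_k)\leq L_\theta(s_0,s_k)=\sum_{i<k}L_\theta(s_i,s_{i+1})
 \leq\sum_{i<k}L_0(s_i,s_{i+1})+2K\mathcal Y.
\]
On the event $\{2K\mathcal Y\leq\eta t^{1/3}\}$, it follows that $|I|\leq2\mathcal N_\eta(F_t)$. We always have $|I|\leq K$. These bounds do not depend on $s,s'$, so the Cauchy--Schwarz inequality gives
\[
 \E\cX_\theta(Kt)\leq\|\mathcal Y\|_2
 \Bigl(2\|\mathcal N_\eta(F_t)\|_2+K\,\P(2K\mathcal Y>\eta t^{1/3})^{1/2}\Bigr).
\]

\smallskip
\emph{Step 3: Choice of constants.}
The last probability is at most $2K^2\delta_0/\eta$, by Markov's inequality. Take $\delta_0=\eta/(2K^4)$. By Lemma~\ref{lem:max} and \eqref{eq:chains},
\[
 \E\cX_\theta(Kt)\leq C_\kappa K^{\kappa/2}\log K\,\bigl(\E\cX_\theta(t)+J(Kt)\bigr).
\]
This gives \eqref{eq:contraction} once $K$ is large.
\end{proof}

Fix the constants $K,\delta_0,t_0$ that correspond to $\kappa=1/6$, and put $\delta_1=\delta_0/(4C_2)$.

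\begin{lemma}[The two implications]\label{lem:bootstrap}
There are an absolute constant $\Lambda>1$ and a time $t_1\geq1$, depending on the wall, such that the following statements hold for $t\geq t_1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $g_\theta(t)\leq\delta_0$, then $g_\theta(u)\leq\delta_1/2$ for all $u\geq\Lambda t$. Moreover, $g_\theta(u)\to0$ as $u\to\infty$, and $\Delta(\theta)=0$.
\item If $\theta\leq\theta_c$ and $d_\theta\leq\delta_1$ on $[t,\Lambda t]$, then $g_\theta(\Lambda t)<\delta_0$.
\end{enumerate}
In addition, $g_{\theta_c}(t)\leq C_3$ for $t\geq t_1$, where $C_3$ is absolute.
\end{lemma}

\begin{proof}
Since $K\geq64$, Proposition~\ref{prop:contraction} shows that for $t\geq t_0$,
\[
 g_\theta(t)\leq\delta_0\quad\Longrightarrow\quad
 g_\theta(Kt)\leq\tfrac12g_\theta(t)+K^{1/6}j(Kt).
\]
By \eqref{eq:j}, we can choose $t_1\geq t_0$ so that
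\[
 K^{1/6}j(u)\leq\delta_2:=\min\{\delta_0/2,\ \delta_1/(8K^{1/3})\}\qquad\text{for }u\geq t_1.
\]
Under the hypothesis of (a), induction gives $g_\theta(K^kt)\leq\delta_0$ and $g_\theta(K^kt)\leq2^{-k}\delta_0+2\delta_2$ for all $k$. Since $j\to0$, it also gives $g_\theta(K^kt)\to0$. The excess is nondecreasing in time, so $g_\theta(u)\leq K^{1/3}g_\theta(K^{k+1}t)$ for $K^kt\leq u\leq K^{k+1}t$. Together with \eqref{eq:apriori}, this proves (a) for every sufficiently large $\Lambda$.

Next, \eqref{eq:dtog} and $d_{\theta_c}\leq C_0$ show that $\limsup_{t\to\infty}g_{\theta_c}(t)$ is bounded by an absolute constant. After enlarging $t_1$, we have $g_\theta(t)\leq g_{\theta_c}(t)\leq C_3$ for $\theta\leq\theta_c$ and $t\geq t_1$. Take $\Lambda=M^k$, with $k$ large enough for (a) and such that $2^{-k}C_3\leq\delta_0/4$. Under the hypothesis of (b), \eqref{eq:dtog} gives
\[
 g_\theta(\Lambda t)\leq\delta_0/4+2C_2\delta_1=3\delta_0/4.\qedhere
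\]
\end{proof}

\subsection{The unbound phase and the threshold}\label{subsec:continuation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
For small $\theta>0$, we have $g_\theta(t_1)\leq\theta\bar\mu t_1^{2/3}\leq\delta_0$. Lemma~\ref{lem:bootstrap}(a) gives $\Delta(\theta)=0$, so $\theta_c>0$.

Put $c_0=\min\{1/2,\delta_1/(2C_0)\}$ and
\[
 \theta_k=\theta_c\bigl(1-(1-c_0)^k\bigr),\qquad T_k=\Lambda^{2k}t_1 .
\]
We prove by induction that
\begin{equation}\label{eq:induction}
 g_{\theta_k}(T_k)\leq\delta_0\qquad\text{for all }k\geq0.
\end{equation}
The case $k=0$ holds because $g_0=0$. Suppose that \eqref{eq:induction} holds for $k$. Lemma~\ref{lem:bootstrap}(a) gives
\begin{equation}\label{eq:dsmall}
 d_{\theta_k}(u)\leq\delta_1/2\qquad\text{for }u\geq\Lambda T_k.
\end{equation}
Since $\theta_{k+1}=(1-c_0)\theta_k+c_0\theta_c$, convexity gives, for the same $u$,
\[
 d_{\theta_{k+1}}(u)\leq d_{\theta_k}(u)+c_0\,d_{\theta_c}(u)\leq\delta_1/2+c_0C_0\leq\delta_1 .
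\]
Lemma~\ref{lem:bootstrap}(b), applied at time $\Lambda T_k$, proves \eqref{eq:induction} for $k+1$.

Every $\theta<\theta_c$ is smaller than some $\theta_k$. By monotonicity and Lemma~\ref{lem:bootstrap}(a), $g_\theta(T)\to0$. By Lemma~\ref{lem:exchange}(i), on a time interval of length $T$ the passage fields $L_\theta$ and $L_0$ differ by at most the excess of that interval. The same bound holds for the heights, uniformly in the initial profile. All the convergence statements now follow from (I1) for the model without a source.

Finally, suppose that $\int w^q\,\nu(dw)<\infty$, and fix $\kappa>0$. Since $g_\theta\to0$, the hypothesis of Proposition~\ref{prop:contraction} for this $\kappa$ holds at all large times. Iterating \eqref{eq:contraction} with $J(t)=O(t^{1/q})$ gives $\E\cX_\theta(T)=O(T^{1/q+\kappa})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
\emph{Step 1: The size of the excess.}
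The upper bound is part of Lemma~\ref{lem:bootstrap}. Suppose that $g_{\theta_c}(t)<\delta_0$ for some $t\geq t_1$. By continuity, the same holds for some $\theta>\theta_c$. Then $\Delta(\theta)=0$ by Lemma~\ref{lem:bootstrap}(a), a contradiction. So $g_{\theta_c}(t)\geq\delta_0$ for all $t\geq t_1$. By Lemma~\ref{lem:bootstrap}(b),
\begin{equation}\label{eq:visible}
 \text{every interval $[t,\Lambda t]$ with $t\geq t_1$ contains a time $u$ with $d_{\theta_c}(u)>\delta_1$.}
\end{equation}

\smallskip
\emph{Step 2: The limit is not $\cL^{-\infty}$.}
Suppose that $L_{\theta_c,\varepsilon}$ converges to $\cL$ along a sequence. Choose $u$ by \eqref{eq:visible} with $t=\varepsilon^{-3/2}$, and pass to a subsequence along which $u/t$ converges. Then the two ordered variables
\[
 u^{-1/3}(L_0(0,u)-2u)\leq u^{-1/3}(L_{\theta_c}(0,u)-2u)
\]
have the same limit law. Their difference therefore tends to zero in probability. It is bounded in $L^2$ by Lemma~\ref{lem:max}, so its mean $d_{\theta_c}(u)$ tends to zero. This contradicts the choice of $u$.

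\smallskip
\emph{Step 3: The lower bound on $\Delta$.}
Choose $u\in[\Lambda T_k,\Lambda^2T_k]$ by \eqref{eq:visible}. By \eqref{eq:dsmall}, $d_{\theta_c}(u)-d_{\theta_k}(u)\geq\delta_1/2$. Put $C_4=2(C_0+1)/\delta_1$. Convexity gives $d_\theta(u)\geq C_0+1$ at $\theta=\theta_c+C_4(\theta_c-\theta_k)$. By \eqref{eq:apriori},
\[
 \Delta\bigl(\theta_c+C_4\theta_c(1-c_0)^k\bigr)\geq u^{-2/3}\geq\bigl(\Lambda^{2k+2}t_1\bigr)^{-2/3}
\]
for all large $k$. Since $\Delta$ is nondecreasing, $\Delta(\theta_c+\delta)\geq\delta^p$ for small $\delta$, for any $p>\frac43\log\Lambda/|\log(1-c_0)|$. Both $\Lambda$ and $c_0$ are absolute.

\smallskip
\emph{Step 4: The upper bound on $\Delta$.}
Suppose that $a=0$ and that $\nu$ has finite mass $|\nu|$. Take $T=\delta^{-2}$. On $(0,T]$, the likelihood ratio of $\mu_{\theta_c+\delta}$ with respect to $\mu_{\theta_c}$ has second moment $\exp(|\nu|T\delta^2/\theta_c)=\exp(|\nu|/\theta_c)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:max},
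\[
 \E\cX_{\theta_c+\delta}(T)\leq C\|\cX_{\theta_c}(T)\|_2\leq CT^{1/3}.
\]
Now \eqref{eq:apriori} gives $\Delta(\theta_c+\delta)\leq CT^{-2/3}=C\delta^{4/3}$.
\end{proof}

\subsection{The bound phase}
This part is the analogue for PNG of the result of Ginsburg \cite{Ginsburg}. We give a short proof through almost-additivity, in the manner of Hammersley \cite{Hammersley}. Constants here depend on the wall and on $\theta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Write $L=L_\theta$ and $\Delta=\Delta(\theta)>0$. By \eqref{eq:tail}, passage values have finite second moments.

\smallskip
\emph{Step 1: Almost-additivity.}
We claim that
\begin{equation}\label{eq:defect}
 \|L(s,t)-L(s,u)-L(u,t)\|_2\leq C\qquad\text{for all }s<u<t.
\end{equation}
The variable in \eqref{eq:defect} is nonnegative. It vanishes if an optimal path for $L(s,t)$ is at the wall at time $u$. Otherwise, let $(v,v')$ be the excursion from the wall that contains $u$, and put $i=\lfloor v\rfloor$ and $k=\lceil v'\rceil$. Replacing the excursion by a stay at the wall loses at most $L_0(i,k)$. So $L_0(i,k)$ bounds the variable in \eqref{eq:defect}.

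If $k-i\geq3$, optimality of the excursion also implies
\begin{equation}\label{eq:excursion}
 L(i+1,k-1)\leq L_0(i,k).
\end{equation}
Fix $r$ with $\E L(0,r)\geq(2+3\Delta/4)r$. The left side of \eqref{eq:excursion} dominates a sum of independent nonnegative copies of $L(0,r)$. Hence it is below $(2+\Delta/2)(k-i)$ with probability at most $Ce^{-c(k-i)}$. The right side is bounded by full-space Poisson passage, so it exceeds this level with probability at most $Ce^{-c(k-i)}$ \cite{Sepp}. Thus \eqref{eq:excursion} has probability at most $Ce^{-c(k-i)}$. Since $\|L_0(i,k)\|_4\leq C(k-i)$, summing over the integers $i\leq u\leq k$ proves \eqref{eq:defect}.

Applying \eqref{eq:defect} to repeated doublings of an interval gives
\begin{equation}\label{eq:mean}
 0\leq(2+\Delta)T-\E L(0,T)\leq C.
\end{equation}

\smallskip
\emph{Step 2: The Gaussian limit.}
Fix $m$. Divide $[0,T]$ into intervals of length $m$ and one remainder, and join them along a balanced binary tree. Each join adds a term of the form \eqref{eq:defect}. At height $h$ in the tree, there are at most $CT/(2^hm)$ such terms, and they are independent. Therefore
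\[
 \Bigl\|L(0,T)-\E L(0,T)-\sum_{0\leq i<\lfloor T/m\rfloor}\bigl(L(im,(i+1)m)-\E L(0,m)\bigr)\Bigr\|_2
 \leq C\sqrt{T/m}+C_m .
\]
The summands are independent and identically distributed. Let $T\to\infty$ and then $m\to\infty$. This shows that $T^{-1}\operatorname{Var}L(0,T)$ converges to some $\sigma^2<\infty$. Together with \eqref{eq:mean}, it also gives the Gaussian limit with variance $\sigma^2$.

\smallskip
\emph{Step 3: The variance is positive.}
Let $E_i=\{L_0(i,i+1)\geq k\}$, which has positive probability for every $k$. By superadditivity, independence, and \eqref{eq:mean}, for $0\leq i\leq T-1$,
\[
 \E[L(0,T)\mid E_i]\geq\E L(0,i)+k+\E L(i+1,T)\geq\E L(0,T)+k-C.
\]
Fix $k\geq C+1$. The events $E_i$ are independent, so Bessel's inequality gives $\operatorname{Var}L(0,T)\geq\lfloor T\rfloor\P(E_0)$. Hence $\sigma>0$.
\end{proof}

\subsection{Necessity of the tail condition}\label{subsec:heavy}

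\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Fix $\theta>0$. By (I1) and (I3), there is an absolute constant $C_5$ such that, for all large $T$ and every $u\in(0,T]$,
\[
 \P\bigl(L_0(0,u)+L_0(u,T)\geq L_0(0,T)-C_5T^{1/3}\bigr)\geq\tfrac12 .
\]
Suppose that $\mu_\theta$ has an atom of size at least $w$ in $(0,T]$, and let $u$ be the first such time. This time is independent of the bulk, and a path through $(0,u)$ collects the atom. Taking $w=(C_5+r)T^{1/3}$ with $r>0$ gives
\begin{equation}\label{eq:bigjump}
 \P\bigl(D_\theta(0,T)\geq rT^{1/3}\bigr)\geq
 \frac12\Bigl(1-\exp\Bigl\{-\frac{\theta\,w^3\nu[w,\infty)}{(C_5+r)^3}\Bigr\}\Bigr).
\end{equation}

If \eqref{eq:tail} fails, take $r=1$. The right side of \eqref{eq:bigjump} is then bounded away from zero along a sequence $T\to\infty$. The ordered variables $L_0(0,T)\leq L_\theta(0,T)$ therefore cannot have the same limit law after centering by $2T$ and scaling by $T^{1/3}$. The first has the GSE limit, so the second does not.

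If $w^3\nu[w,\infty)$ is unbounded as $w\to\infty$, take $r=4(C_0+1)$. The right side of \eqref{eq:bigjump} exceeds $1/4$ for some large $T$, so $d_\theta(T)\geq C_0+1$. The upper bound on $d_\theta$ in \eqref{eq:apriori} holds for every wall, and it gives $\Delta(\theta)>0$. Since $\theta>0$ was arbitrary, $\theta_c=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBCS} J.~Baik, G.~Barraquand, I.~Corwin, and T.~Suidan, \emph{Pfaffian Schur processes and last passage percolation in a half-quadrant}, Ann. Probab. \textbf{46} (2018).

\bibitem{BR} J.~Baik and E.~M. Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. \textbf{109} (2001).

\bibitem{BC} G.~Barraquand and I.~Corwin, \emph{Stationary measures for the log-gamma polymer and KPZ equation in half-space}, Ann. Probab. \textbf{51} (2023).

\bibitem{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly, \emph{Last passage percolation with a defect line and the solution of the slow bond problem}, arXiv:1408.3464.

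\bibitem{CCFS} J.~T. Chayes, L.~Chayes, D.~S. Fisher, and T.~Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. \textbf{57} (1986).

\bibitem{Chen} K.~Chen, \emph{Half-space polynuclear growth: KPZ universality}, arXiv:2611.01475.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022).

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag, \emph{The scaling limit of the longest increasing subsequence}, arXiv:2104.08223.

\bibitem{DZ} D.~Dauvergne and L.~Zhang, \emph{The directed landscape in half-space}, arXiv:2604.10020.

\bibitem{GZ} S.~Ganguly and L.~Zhang, \emph{Fractal geometry of the space-time difference profile in the directed landscape via construction of geodesic local times}, arXiv:2204.01674.

\bibitem{Ginsburg} V.~Ginsburg, \emph{Pinning, diffusive fluctuations, and Gaussian limits for half-space directed polymer models}, Electron. J. Probab. \textbf{29} (2024).

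\bibitem{Hammersley} J.~M. Hammersley, \emph{Generalization of the fundamental theorem on subadditive functions}, Proc. Cambridge Philos. Soc. \textbf{58} (1962).

\bibitem{Johansson} K.~Johansson, \emph{Discrete polynuclear growth and determinantal processes}, Comm. Math. Phys. \textbf{242} (2003).

\bibitem{Kardar} M.~Kardar, \emph{Depinning by quenched randomness}, Phys. Rev. Lett. \textbf{55} (1985).

\bibitem{Pitman} J.~W. Pitman, \emph{One-dimensional Brownian motion and the three-dimensional Bessel process}, Adv. in Appl. Probab. \textbf{7} (1975).

\bibitem{SSZ} S.~Sarkar, A.~Sly, and L.~Zhang, \emph{Infinite order phase transition in the slow bond TASEP}, arXiv:2109.04563.

\bibitem{SI} T.~Sasamoto and T.~Imamura, \emph{Fluctuations of the one-dimensional polynuclear growth model in half-space}, J. Stat. Phys. \textbf{115} (2004).

\bibitem{Sepp} T.~Sepp\"al\"ainen, \emph{Large deviations for increasing sequences on the plane}, Probab. Theory Related Fields \textbf{112} (1998).

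\bibitem{Slade} G.~Slade, \emph{The lace expansion and its applications}, Lecture Notes in Math. 1879, Springer, 2006.

\bibitem{ZhangTASEP} X.~Zhang, \emph{TASEP in half-space}, preprint, 2024.
\end{thebibliography}

\end{document}
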